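# A short proof of the double ramification formula with target varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We reprove the formula of Janda, Pandharipande, Pixton and Zvonkine for the double ramification cycle with a target variety, without virtual localization or orbifold Gromov–Witten theory. For semistable line bundles, the formula follows from Thom–Porteous and Riemann–Roch. We extend it to all line bundles by induction on instability. The inductive step compares the degrees of two polynomials in one variable. The same argument proves Pixton's double ramification relations.

## 1. Introduction

We work over $\mathbb C$, with rational Chow groups. Let $X$ be a nonsingular projective variety with a line bundle $S$. Fix $g\ge0$, a class $\beta\in H_2(X,\mathbb Z)$, and integers $A=(a_1,\dots,a_n)$ with $\sum a_i=\int_\beta c_1(S)$.

Let $\overline M=\overline{\mathcal M}_{g,n,\beta}(X)$. Let $\epsilon:\overline M^\sim\to\overline M$ be the space of stable maps to the rubber $\mathbb P(\mathcal O_X\oplus S)$ with contact orders $A$. The double ramification cycle is
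$$\mathsf{DR}_{g,A,\beta}(X,S)=\epsilon_*[\overline M^\sim]^{\rm vir}.$$

**Theorem 1** ([JPPZ2]). *The class $\mathsf{DR}_{g,A,\beta}(X,S)$ is the constant term in $r$ of the codimension $g$ part of*
$$\sum_{\Gamma,w}\frac{r^{-h^1(\Gamma)}}{|\mathrm{Aut}\,\Gamma|}\,j_{\Gamma*}\left(\prod_{i=1}^n e^{\frac12a_i^2\psi_i+a_i\xi_i}\prod_{v}e^{-\frac12\eta(v)}\prod_{(h,h')}\frac{1-e^{-\frac12w(h)w(h')(\psi_h+\psi_{h'})}}{\psi_h+\psi_{h'}}\cap[\overline M_\Gamma]^{\rm vir}\right).$$

Here $\Gamma$ runs over stable graphs with a curve class $\beta(v)$ at each vertex, and $j_\Gamma:\overline M_\Gamma\to\overline M$ is the gluing map. We have $\xi_i=\mathrm{ev}_i^*c_1(S)$, and $\eta(v)$ is the push-forward of $c_1(f^*S)^2$ from the curve at $v$. The function $w$ assigns an element of $\{0,\dots,r-1\}$ to each half-edge. Modulo $r$, it equals $a_i$ on the $i$th leg, sums to $0$ on each edge $(h,h')$, and sums to $\int_{\beta(v)}c_1(S)$ at each vertex. The expression is polynomial in $r$ for large $r$.

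### Previous proofs

The case where $X$ is a point is the main theorem of [JPPZ1]. The proof in [JPPZ2] has two parts. The first is a Riemann–Roch calculation on spaces of $r$th roots, adapted from Chiodo [Ch2]. The second is virtual localization on the space of orbifold relative stable maps to a root stack of $\mathbb P(\mathcal O_X\oplus S)$.

Bae, Holmes, Pandharipande, Schmitt and Schwarz [BHPSS] deduced from Theorem 1 a universal formula on the Picard stack. They also deduced from [CJ, Bae] that Pixton's expression vanishes there in codimension greater than $g$.

Chiodo and Holmes [CH] showed that Thom–Porteous can replace localization once the line bundle has been made quasi-stable on a blow-up of the base. This gives a short proof of the formula for the *logarithmic* cycle. Their route to Theorem 1 again reduces to localization, as the current version of their paper points out. I know of no earlier proof that avoids it.

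### What is new

The statements proved here are known. The new contribution is an elementary argument that extends the formula from semistable line bundles to all line bundles.

The unstable locus is a union of smooth strata. On a stratum of codimension $k$, the curve is cut into two pieces by $k$ nodes. Moving one unit of degree from one piece onto each of these nodes gives a $\mathbb G_m$-equivariant degeneration, along which classes become polynomials in the equivariant parameter $t$. We show three things:

* A nonzero class supported on the stratum has degree at least $k$ in $t$.
* The double ramification class has degree less than $k$, by a dimension count.
* Pixton's class has degree less than $k$, by a congruence modulo $r$.

So if the two classes agree off the stratum, they agree everywhere.

This replaces the whole localization part of [JPPZ2]: the auxiliary moduli space and its virtual class, the fixed loci, the virtual normal bundles, and the comparison of virtual classes for gerbes. No logarithmic modification or compactified Jacobian is needed. Virtual classes appear only in Section 5, where we unwind the definition of $\mathsf{DR}$.

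The Euler class argument is that of Atiyah and Bott [AB], and the degree bound resembles the one characterizing stable envelopes [MO]. The semistable case follows ideas of [CH] and [JPPZ2], but is proved here in full.

Besides standard intersection theory, we use the following, each stated where it is needed:

* Pixton's polynomiality lemma, which is required to state Theorem 1;
* the moduli of $r$th roots;
* Riemann–Roch for Deligne–Mumford stacks;
* the construction of the rubber virtual class.

None of these depends on a double ramification formula.

## 2. The universal statement

### Weightings

Let $\Gamma$ be a finite graph without legs, with vertices $V$, edges $E$ and a function $\delta:V\to\mathbb Z$. A *weighting mod $r$* assigns $w(h)\in\{0,\dots,r-1\}$ to each half-edge. Modulo $r$, the weights must sum to $0$ on each edge and to $\delta(v)$ at each vertex. For an edge $e=(h,h')$, put $q_e=\frac12w(h)w(h')$.

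If $\Gamma$ is connected and $\sum\delta(v)=0$, the weightings form a torsor under $H_1(\Gamma,\mathbb Z/r)$. We then write
$$\langle Q\rangle=r^{-h^1(\Gamma)}\sum_wQ(w)$$
for the average of a function $Q$. Contracting an edge whose weights do not occur in $Q$ does not change $\langle Q\rangle$, because contraction is surjective on $H_1$.

**Polynomiality** (Pixton, [JPPZ1, Appendix, Proposition 3″]). *If $Q$ is a polynomial in the weights and $r$, then $\langle Q\rangle$ is a polynomial in $r$ for large $r$.*

### Pixton's class

Let $\mathfrak P$ be the smooth stack of pairs $(C,L)$, where $C$ is a prestable curve of genus $g$ and $L$ is a line bundle of total degree $0$. We equip the dual graph of $C$ with $\delta(v)=\deg L|_{C_v}$. Let $\mathfrak Z\subset\mathfrak P$ be the closure of the locus where $C$ is smooth and $L$ is trivial. It has codimension $g$.

For a family $(\pi:C\to T,L)$, put $\xi=c_1(L)$ and $\eta=\pi_*(\xi^2)$. Let $j_m:T^{(m)}\to T$ parametrize ordered $m$-tuples of distinct nodes in a fibre, each with an ordering of its branches. This is the base change of a finite unramified map of smooth stacks. The normal bundle of that map has Chern roots $\ell_i=-\psi_i-\psi_i'$, where $\psi_i,\psi_i'$ are the cotangent classes at the $i$th node.

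For a class $\gamma$ on $T^{(m)}$, define an operational class on $T$ by
$$[\gamma]_m\cap\alpha=\frac1{2^m m!}\,j_{m*}(\gamma\cap j_m^!\alpha).$$
Pixton's class is
$$\mathsf P(r)=e^{-\eta/2}\sum_{m\ge0}\left[\left\langle\prod_{i=1}^m\frac{e^{q_i\ell_i}-1}{\ell_i}\right\rangle\right]_m. \tag{1}$$
The average is over weightings of the dual graph of the fibre, and its coefficients are locally constant on $T^{(m)}$. Write $\mathsf P^d$ for the constant term in $r$ of the codimension $d$ part.

The space $T^{(m)}\times_TT^{(m')}$ is a disjoint union of spaces $T^{(m'')}$, indexed by the ways two tuples can overlap. By the excess intersection formula, a product of two brackets is a sum over these overlaps, with a factor $\ell_i$ for each common node [GP, Appendix A].

In particular, let $q$ be a locally constant function on $T^{(1)}$ that does not depend on the order of the branches. Then
$$[q]_1[\gamma]_m=\Big[\gamma\sum_{i=1}^m q_i\ell_i\Big]_m+(m+1)[\gamma\, q_{m+1}]_{m+1}.$$
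It follows that
$$\exp[q]_1=\sum_{m\ge0}\left[\prod_{i=1}^m\frac{e^{q_i\ell_i}-1}{\ell_i}\right]_m, \tag{2}$$
since, after replacing $q$ by $uq$, both sides solve $dG/du=[q]_1G$ with $G(0)=1$.

### Polarizations

Let $\mathfrak X_\nu$ be the stack of triples $(C,L,H)$, where $(C,L)\in\mathfrak P$, the line bundle $H$ has degree $\nu$, and both $H$ and $H\otimes L$ are very ample with vanishing $H^1$. It is smooth over $\mathfrak P$.

Choosing bases of sections of these two bundles gives a $\mathbb G_m^2$-torsor over an open subscheme of a Hilbert scheme of $\mathbb P^{\nu-g}\times\mathbb P^{\nu-g}$. So $\mathfrak X_\nu$ is the quotient of a smooth quasi-projective scheme by a linearized action of $GL_{\nu-g+1}^2$.

We use the Chow groups of [EG]. In any bounded range of codimensions, the Chow groups of an open substack of $\mathfrak X_\nu$ are those of a quasi-projective scheme smooth over it. We also write $[\mathfrak Z]$ for any smooth pull-back of this cycle.

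**Theorem 2.** *On every $\mathfrak X_\nu$ we have $\mathsf P^g=[\mathfrak Z]$, and $\mathsf P^d=0$ for $d>g$.*

We prove this in Sections 3 and 4, and deduce Theorem 1 in Section 5.

## 3. Semistable line bundles

A *subcurve* $Y\subset C$ is a union of irreducible components, possibly empty or all of $C$. Let $k(Y)$ be the number of nodes joining $Y$ to the complementary subcurve $Y^c$. The *surplus* of $Y$ is
$$s(Y)=2\deg_YL-k(Y).$$
We call $L$ *semistable* if $s(Y)\le0$ for all $Y$.

**Proposition 3.** *Theorem 2 holds on the semistable locus.*

It suffices to prove the identities on a quasi-projective scheme $B$ that is smooth over this locus.

We recall the moduli of roots [Ch1]. Adjoining an $r$th root $z$ of the smoothing parameter of each node gives a smooth Deligne–Mumford stack $B'$, proper and flat of degree $1$ over $B$. It carries a twisted curve, given near each node by $[\{xy=z\}/\mu_r]$, where $\zeta\in\mu_r$ multiplies $x$ by $\zeta$ and $y$ by $\zeta^{-1}$.

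The $r$th roots of $L$ on this curve form a stack $B_r$. It is a $\mu_r$-gerbe over a finite étale cover of $B'$ of degree $r^{2g}$. Write $\rho:B_r\to B$ for the projection, $\pi:\mathcal C\to B_r$ for the twisted curve, and $\mathcal L$ for the universal root.

Give the branch with coordinate $x$ the weight $w\in\{0,\dots,r-1\}$ for which $\zeta$ multiplies a local generator of $\mathcal L$ by $\zeta^{-w}$. These weights form a weighting. On each fibre, every weighting occurs for exactly $r^{2g-h^1(\Gamma)}$ roots. Hence, for a class $\gamma$ on $B^{(m)}$ and a function $Q$ of the weights at the $m$ nodes,
$$r^{1-2g}\rho_*[Q\,\rho^*\gamma]_m=[\langle Q\rangle\gamma]_m. \tag{3}$$
Brackets and $\psi$ classes on $B_r$ always refer to the coarse curve, so $B_r^{(m)}=B_r\times_BB^{(m)}$.

We compute the Chern classes of $-R\pi_*\mathcal L$ in two ways.

### Step 1: Thom–Porteous

*A nonzero section of $\mathcal L$ on a fibre vanishes nowhere.* Indeed, its $r$th power is a section of $L$ on the coarse curve. Let $Y$ be the union of the components on which this section is not identically zero. It vanishes where $Y$ meets $Y^c$, so $\deg_YL\ge k(Y)$. Semistability forces $k(Y)=0$, so $Y=C$. Since $\deg L=0$, there are no zeros.

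Let $Z\to B$ be the pull-back of the zero section of $\mathfrak P$. It represents the condition that $L$ is the pull-back of a line bundle $\Lambda$ on the base. It is smooth over the stack of prestable curves, so it is reduced and smooth curves are dense in it. Its dimension is $\dim B-g$.

Represent $R\pi_*\mathcal L$ by a map of vector bundles $F_0\to F_1$, so that $\operatorname{rk}F_1-\operatorname{rk}F_0=g-1$. On the bundle of lines $\mathbb P(F_0)$, this map gives a section of $F_1(1)$. Its zero stack $Z_r$ parametrizes line bundles $N$ on the base together with a fibrewise nonzero map $\pi^*N\to\mathcal L$.

By the first paragraph, every such map is an isomorphism. So $Z_r$ is the gerbe of $r$th roots of $\Lambda$ over $Z\times_BB'$. This has two consequences.

* For $r=1$, it shows that the monomorphism $Z\to B$ is proper. Thus $Z$ is closed, and $[Z]=[\mathfrak Z]$.
* For every $r$, the stack $Z_r$ has the expected dimension and has degree $1/r$ over $Z$. On it, $\mathcal O(-r)\cong\Lambda$.

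Therefore $[Z_r]=c_{\rm top}(F_1(1))$. Multiply by $c_1(\mathcal O(1))^u$, where $u\ge0$. The push-forward to $B_r$ is $c_{g+u}(F_1-F_0)$. Pushing on to $B$ gives
$$r^{2u+1}\rho_*c_{g+u}(-R\pi_*\mathcal L)=r^u\,(-c_1\Lambda)^u\cap[Z]. \tag{4}$$

### Step 2: Riemann–Roch

Let $K=c_1(\omega_\pi)$, and let $\mathsf B_m$ be the Bernoulli polynomials. We claim that Chiodo's formula holds:
$$\operatorname{ch}R\pi_*\mathcal L=\pi_*\Big(\frac{e^{\xi/r}K}{e^K-1}\Big)+\left[e^{\xi/r}\sum_{m\ge2}\frac{\mathsf B_m(w/r)}{m!}\,\frac{\psi^{m-1}-(-\psi')^{m-1}}{\psi+\psi'}\right]_1. \tag{5}$$

We derive it, as in [Ts], from Toën's Riemann–Roch theorem [To]. That theorem applies to proper maps of smooth Deligne–Mumford stacks with quasi-projective coarse spaces, and gives
$$\operatorname{ch}R\pi_*\mathcal L=\sum_{(\mathcal I,\zeta)}\pi_*\left(\frac{\operatorname{ch}_\zeta(\mathcal L|_{\mathcal I})}{\operatorname{ch}_\zeta(\lambda_{-1}N^\vee_{\mathcal I/\mathcal C})}\operatorname{td}(T_{\mathcal I}-\pi^*T_{B_r})\right).$$
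The sum is over the components of the relative inertia stack, and $\operatorname{ch}_\zeta$ weights each eigenbundle of the automorphism $\zeta$ by its eigenvalue. Here the relative inertia consists of $\mathcal C$ itself and the nodes with $\zeta\in\mu_r\setminus\{1\}$.

Let $i:\mathcal N\to\mathcal C$ be the stack of nodes with ordered branches. Its conormal bundle has Chern roots $a=\psi/r$ and $b=\psi'/r$. Locally $\mathcal N$ is a $\mu_r$-gerbe over $\{z=0\}$, while $B_r^{(1)}$ is $\{z^r=0\}$. Hence $\frac12\pi_*i_*\gamma=r^{-2}[\gamma]_1$. Put
$$\Phi_\zeta=\frac{e^{a+b}-1}{a+b}\cdot\frac{\zeta^{-w}}{(1-\zeta e^a)(1-\zeta^{-1}e^b)}.$$

The nodes contribute $r^{-2}[e^{\xi/r}\sum_{\zeta\ne1}\Phi_\zeta]_1$. The component $\mathcal C$ contributes $\pi_*(e^{\xi/r}\operatorname{td}T_\pi)$, where Mumford's computation for the local model $xy=z$ [Mu, §5] gives
$$\operatorname{td}T_\pi=\frac K{e^K-1}+\frac12\,i_*\Big(\Phi_1-\frac1{ab}\Big).$$

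Expanding geometric series proves the identity of rational functions
$$\frac1r\sum_{\zeta^r=1}\frac{\zeta^{-w}}{(1-\zeta x)(1-\zeta^{-1}y)}=\frac1{1-xy}\left(\frac{x^w}{1-x^r}+\frac{y^{r-w}}{1-y^r}\right).$$
Consequently
$$\frac1{r^2}\Big(\sum_{\zeta^r=1}\Phi_\zeta-\frac1{ab}\Big)=\frac1{\psi+\psi'}\left(\frac{e^{(w/r)\psi}}{e^\psi-1}+\frac{e^{(1-w/r)\psi'}}{e^{\psi'}-1}-\frac1\psi-\frac1{\psi'}\right).$$
Formula (5) now follows from the generating function of the $\mathsf B_m$ and the symmetry $\mathsf B_m(1-x)=(-1)^m\mathsf B_m(x)$.

### Step 3: the constant term

Call a family of classes on the stacks $B_r$ *polynomial* if it is a finite sum of terms $[Q\,\rho^*\gamma]_m$. Here $\gamma$ is a fixed class on $B^{(m)}$, and $Q$ is a fixed polynomial in $r$ and the weights. By the product rule of Section 2, polynomial families form a ring $\mathcal R$. By (3) and polynomiality, $r^{1-2g}\rho_*$ sends them to polynomials in $r$, for large $r$.

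Formula (5) shows that $r^{k+1}\operatorname{ch}_k(R\pi_*\mathcal L)\in\mathcal R$. Thus $r^{2k}\operatorname{ch}_k\in r\mathcal R$ for $k\ge2$. Since $\mathsf B_2(x)=x^2-x+\frac16$ and $q=\frac12w(r-w)$, it also gives
$$-r^2\operatorname{ch}_1\equiv-\tfrac12\eta+[q]_1\pmod{r\mathcal R}.$$
Therefore, in each codimension,
$$\sum_dr^{2d}c_d(-R\pi_*\mathcal L)=\exp\Big(\sum_{k\ge1}(-1)^k(k-1)!\,r^{2k}\operatorname{ch}_k\Big)\equiv e^{-\eta/2}\exp[q]_1\pmod{r\mathcal R}.$$

Apply $r^{1-2g}\rho_*$. By (2) and (3), the right side becomes $\mathsf P(r)$. So the left side of (4) has constant term $\mathsf P^{g+u}$. The right side of (4) has constant term $[Z]$ if $u=0$, and $0$ if $u>0$. This proves Proposition 3. ∎

## 4. From semistable line bundles to all line bundles

Let $\Delta$ denote either $\mathsf P^g-[\mathfrak Z]$, or $\mathsf P^d$ for some $d>g$. We must show that $\Delta=0$ on $\mathfrak X=\bigsqcup_\nu\mathfrak X_\nu$.

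### A lemma on averages

**Lemma 4.** *Let $\Gamma$ be connected, with $\sum\delta(v)=0$. Let $J$ be a set of $k$ edges whose removal disconnects $\Gamma$. Let $c$ and $Q$ be polynomials in the weights with rational coefficients. Suppose that, for every $r$, the value of $c$ on a weighting mod $r$ lies in $r\mathbb Z$ and depends only on the weights on $J$. Then $\langle c^jQ\rangle$ has constant term zero for all $j\ge k$.*

*Proof.* We first prove a divisibility, by Pixton's argument from [JPPZ1, Appendix]:

$(*)$ For any graph $G$, any $\delta$, any prime $p$, and any monomial $Q_0$ of degree less than $p-1$, the sum of $Q_0$ over the weightings mod $p$ is divisible by $p^{h^1(G)}$.

The sum factors over connected components, so assume $G$ is connected. Assume also that $\sum\delta(v)\equiv0$, since otherwise the sum is empty. Orient the edges, and let $x_e$ be the weight of the initial half of $e$. Then $Q_0=\prod_ef_e(x_e)$, where $f_e(x)\equiv\pm x^{d_e}\pmod p$ and $\sum d_e=\deg Q_0$.

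Impose the $|V|-1$ independent vertex conditions using characters of $\mathbb Z/p$. The sum becomes $p^{1-|V|}$ times a sum of terms
$$\zeta\prod_{e}\sum_{x=0}^{p-1}f_e(x)\zeta_e^x,$$
where $\zeta$ and the $\zeta_e$ are $p$th roots of unity.

Expand $\zeta_e^x=\sum_i\binom xi(\zeta_e-1)^i$. The $p$-adic valuation of $\zeta_e-1$ is at least $1/(p-1)$. Also $\sum_xf_e(x)\binom xi\equiv0\pmod p$ when $i+d_e<p-1$, because a polynomial of degree less than $p-1$ sums to zero over $\mathbb F_p$. So the factor at $e$ has valuation at least $1-d_e/(p-1)$. The whole sum therefore has valuation greater than $|E|-|V|=h^1(G)-1$. It is an integer, so $(*)$ follows.

Now let $r=p$ be a large prime, and fix the weights on $J$. Then $c^j$ is a fixed multiple of $p^k$. The remaining weights run over the weightings of $\Gamma\setminus J$ for a modified $\delta$. Since $J$ disconnects $\Gamma$,
$$h^1(\Gamma\setminus J)\ge h^1(\Gamma)-k+1.$$
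By $(*)$, the sum of $c^jQ$ has valuation at least $h^1(\Gamma)+1$. So the value of the polynomial $\langle c^jQ\rangle$ at $p$ has positive valuation, and hence so does its constant term. This holds for all large $p$, so the constant term is zero. ∎

### The strata

Define the *size* of a subcurve to be $\deg_YH/\deg H$. Write $Y\wedge Y'$ for the union of the components common to $Y$ and $Y'$. Counting nodes gives
$$s(Y)+s(Y')\le s(Y\wedge Y')+s(Y\cup Y'). \tag{6}$$

Let $M\ge1$ be an integer and $\Sigma\subset\mathbb Q$ a finite set. Let $\mathfrak U(M,\Sigma)\subset\mathfrak X$ be the locus where every subcurve has surplus at most $M$, and those of surplus $M$ have size in $\Sigma$. This locus is open, because a subcurve keeps its surplus and size under specialization.

The semistable locus is $\mathfrak U(1,\emptyset)$. On $\mathfrak X_\nu$ we have
$$\mathfrak U(M+1,\emptyset)=\mathfrak U(M,\{0,\tfrac1\nu,\tfrac2\nu,\dots,1\}),$$
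and this is all of $\mathfrak X_\nu$ for large $M$. By Proposition 3 and induction on $M$ and $|\Sigma|$, Theorem 2 follows from the next statement.

**Proposition 5.** *Let $\tau=\min\Sigma$. If $\Delta$ vanishes on $\mathfrak U(M,\Sigma\setminus\{\tau\})$, then it vanishes on $\mathfrak U(M,\Sigma)$.*

Let $\iota:\mathfrak S\to\mathfrak U(M,\Sigma)$ be the reduced closed complement of the smaller open set. At a point of $\mathfrak S$, there is a subcurve $Y$ of surplus $M$ and size $\tau$. If $Y'$ also has surplus $M$, then so does $Y\wedge Y'$, by (6). Its size is then at least $\tau$. Since $H$ is ample,
$$\text{every subcurve of surplus }M\text{ contains }Y. \tag{7}$$

In particular, $Y$ is unique. So near this point, $\mathfrak S$ is exactly the locus where the $k=k(Y)$ nodes joining $Y$ to $Y^c$ persist. Thus $\mathfrak S$ is smooth of codimension $k$, and the Chern roots of its normal bundle are the classes $\ell_1,\dots,\ell_k$ of these nodes. We have $k\ge1$, since $s(\emptyset)=s(C)=0<M$.

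### The degeneration

Fix $\nu$ and a connected component of $\mathfrak S\cap\mathfrak X_\nu$. Let $T$ be its finite étale cover on which the $k$ nodes are numbered $p_1,\dots,p_k$. Over $T$ we have $C=Y\cup Y^c$.

Blow up $Y\times\mathbb A^1$ along the $p_i\times0$. Glue the result to $Y^c\times\mathbb A^1$ along the strict transforms of the $p_i\times\mathbb A^1$. This gives a family of prestable curves $\widetilde C\to T\times\mathbb A^1$, equivariant for the scaling action on $\mathbb A^1$.

Away from $0$, the fibre is $C$. Over $0$, the node $p_i$ is replaced by a rational curve $R_i$. This curve meets the strict transform $Y_0$ of $Y\times0$ at a node $e_i'$, and meets $Y^c$ at a node $e_i''$.

The subscheme $Y_0$ is an invariant Cartier divisor on $\widetilde C$. Put
$$\widetilde L=L(Y_0),\qquad\widetilde H=\big(H^{\otimes a}(Y_0)\big)^{\otimes b}.$$
Thus $\widetilde L$ has degree $1$ on each $R_i$, and restricts to $L(-\sum p_i)$ on the fibres of $Y_0$. For $a>k$ and $b\gg0$, we obtain a morphism
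$$\sigma:T\times[\mathbb A^1/\mathbb G_m]\to\mathfrak X_{ab\nu}.$$

We choose the same $a,b$ for the finitely many $T$. We also take $b$ large enough that $H\mapsto H^{\otimes ab}$ defines a map $\theta:\mathfrak X_\nu\to\mathfrak X_{ab\nu}$. This map is étale, lies over $\mathfrak P$, and preserves sizes. Away from $0$, the map $\sigma$ agrees with $\theta$.

**Lemma 6.** *The morphism $\sigma$ lands in $\mathfrak S$.*

*Proof.* Let $W$ be a subcurve of a central fibre. Let $Y'\subset C$ consist of the components of $W$ other than the $R_i$. We claim that
$$s(W)\le s(Y'\wedge Y)+s(Y'\cup Y)-s(Y). \tag{8}$$

The degrees of $L$, and the nodes other than the $p_i$, contribute equally to both sides. At $p_i$, let $x,y,z\in\{0,1\}$ record whether $W$ contains the adjacent component of $Y_0$, the curve $R_i$, and the adjacent component of $Y^c$. The contribution to the right side is $z-x$. The contribution to the left side is
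$$2(y-x)-|y-x|-|y-z|\le z-x,$$
with equality only if $y\ge x$. This proves (8), and hence $s(W)\le M$.

Suppose $s(W)=M$. Then (8) is an equality and $s(Y'\wedge Y)=M$. By (7), $Y'\supset Y$, and so $W$ contains every $R_i$. Thus $W$ is the specialization of $Y'$. They have the same surplus and size, so the size of $W$ lies in $\Sigma$.

Finally, the specialization $Y_0\cup\bigcup R_i$ of $Y$ has surplus $M$ and size $\tau$. ∎

We have
$$\mathrm{CH}^*(T\times[\mathbb A^1/\mathbb G_m])=\mathrm{CH}^*(T\times B\mathbb G_m)=\mathrm{CH}^*(T)[t],$$
where the first identification is restriction to the origin and $t$ is the class of the origin. So we may compute $\sigma^*$ on the central fibre. There
$$\ell_{e_i'}=t,\qquad\ell_{e_i''}=\ell_i-t,\qquad\sigma^*\eta=\eta+(2\deg_YL-k)\,t. \tag{9}$$

The first formula holds because the coordinate on $\mathbb A^1$ is a smoothing parameter for $e_i'$. The second holds because blowing up twists the normal bundle of $p_i\times\mathbb A^1$ by $\mathcal O(-R_i)$. The third is the expansion of $\pi_*((\xi+Y_0)^2)$, since $L$ and $\mathcal O(Y_0)$ have degrees $\deg_YL$ and $-k$ on $Y_0$.

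### Two degree bounds

**Lemma 7.** *For every $d$, the class $\sigma^*\mathsf P^d$ has degree less than $k$ in $t$.*

*Proof.* The $2k$ nodes $e_i',e_i''$ persist over all of $T\times B\mathbb G_m$. In (1), each such node $e$ is either omitted from the tuple, or included with the excess factor $\ell_e$. Together these cases contribute
$$1+\ell_e\cdot\frac{e^{q_e\ell_e}-1}{\ell_e}=e^{q_e\ell_e}.$$
The group $\mathbb G_m$ acts trivially on the curve near all other nodes. So (9) gives
$$\sigma^*\mathsf P(r)=e^{-\eta/2}\sum_m\left[\left\langle e^{tc/2}\prod_{i=1}^ke^{q_{e_i''}\ell_i}\prod_e\frac{e^{q_e\ell_e}-1}{\ell_e}\right\rangle\right]_m'.$$
The prime restricts to $m$-tuples of the other nodes, $e$ runs over the tuple, and
$$c=\sum_{i=1}^k(2q_{e_i'}-2q_{e_i''})-(2\deg_YL-k).$$
The variable $t$ occurs only in $e^{tc/2}$.

Let $u_i$ be the weight of the half of $e_i'$ on $Y_0$. Since $\widetilde L$ has degree $1$ on $R_i$, the half of $e_i''$ on $R_i$ has weight $u_i+1$ modulo $r$. So $c$ depends only on the $u_i$. Summing the vertex conditions over $Y_0$ gives $\sum u_i\equiv\deg_YL-k$. Hence
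$$c\equiv\sum_i\big((u_i+1)^2-u_i^2\big)-2\deg_YL+k=2\Big(\sum_iu_i+k-\deg_YL\Big)\equiv0\pmod r.$$

The coefficient of $t^j$ is a combination of fixed classes with coefficients of the form $\langle c^jQ\rangle$. Lemma 4, applied to $J=\{e_1',\dots,e_k'\}$, shows that these have constant term zero for $j\ge k$. ∎

**Lemma 8.** *The class $\sigma^*[\mathfrak Z]$ has degree less than $k$ in $t$.*

*Proof.* At any point of $\mathfrak Z$, the line bundle is trivial on the complement of the nodes. To see this, choose a smoothing over a discrete valuation ring on whose generic fibre the bundle is trivial. For each component of the special fibre, the trivializing section can be rescaled by a power of the uniformizer so that it generates the bundle along that component, away from the nodes.

Let $D\subset T$ be the closed set of points whose central fibre lies in $\mathfrak Z$. At a point $(C,L,H)$ of $D$, the bundle $L$ is trivial away from the nodes of $C$, because it agrees there with $\widetilde L$. So its pull-back to the normalization is given by a divisor supported over the nodes. For fixed $C$, this leaves countably many points in the Picard scheme of the normalization, which has dimension $g-h^1(\Gamma)$.

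Curves with dual graph $\Gamma$ have codimension $|E|-k$ in $T$. The map $\mathfrak X\to\mathfrak P$ is smooth, and so is pull-back of line bundles to the normalization. Hence the part of $D$ with dual graph $\Gamma$ has codimension in $T$ at least
$$|E|-k+g-h^1(\Gamma)=g-k+|V|-1>g-k.$$
The last inequality holds because $C$ is reducible.

Write $\sigma^*[\mathfrak Z]=\sum_j\gamma_jt^j$, with $\gamma_j\in\mathrm{CH}^{g-j}(T)$. Every $\gamma_j$ vanishes on $T\setminus D$. For $j\ge k$, we have $g-j<\operatorname{codim}D$, so $\gamma_j=0$ by excision. ∎

### Proof of Proposition 5

By hypothesis and excision, $\Delta=\iota_*\gamma$ on $\mathfrak U(M,\Sigma)\cap\mathfrak X_{ab\nu}$, for some class $\gamma$. In the family $\sigma$, the nodes bounding the distinguished subcurve are the $e_i''$. Lemma 6, the self-intersection formula and (9) give
$$\sigma^*\Delta=\sigma^*\gamma\cdot\prod_{i=1}^k(\ell_i-t).$$

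The left side has degree less than $k$ in $t$, by Lemmas 7 and 8. The product on the right has degree $k$ and leading coefficient $\pm1$. Hence $\sigma^*\gamma=0$.

Restricting away from the origin shows that $\theta^*\gamma$ vanishes on each $T$. Since we use rational coefficients, it vanishes on $\mathfrak S\cap\mathfrak X_\nu$. So on $\mathfrak U(M,\Sigma)\cap\mathfrak X_\nu$,
$$\Delta=\theta^*\Delta=\iota_*\theta^*\gamma=0.$$
As $\nu$ was arbitrary, this proves Proposition 5 and Theorem 2. ∎

## 5. Proof of Theorem 1

### The two virtual classes

Let $\mathfrak P_n\to\mathfrak P$ be the smooth map that adds $n$ markings, and let $\mathfrak Z_n$ be the preimage of $\mathfrak Z$. Define
$$\varphi:\overline M\to\mathfrak P_n,\qquad L=f^*S\Big(-\sum a_ix_i\Big).$$

Through $N=L(\sum a_ix_i)$, we may regard $\mathfrak P_n$ as a stack of prestable maps to $B\mathbb G_m$. Then $\varphi$ is composition with the smooth map $X\to B\mathbb G_m$ given by $S$. It has the relative perfect obstruction theory $(R\pi_*f^*T_{X/B\mathbb G_m})^\vee$, and hence a virtual pull-back $\varphi^!$ [Ma]. The sequence $0\to\mathcal O_X\to T_{X/B\mathbb G_m}\to T_X\to0$ gives the usual compatibility
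$$[\overline M]^{\rm vir}=\varphi^![\mathfrak P_n].$$

Rubber targets over $X$ are likewise pulled back from $B\mathbb G_m$. Let $\mathfrak R\to\mathfrak P_n$ be the universal rubber space. Over $(C,x_i,N)$, it parametrizes a contraction $C'\to C$ of unstable rational components, together with a stable lift of this map to the rubber $\mathbb P(\mathcal O_C\oplus N)$ with contact orders $A$. We use the standard construction of the rubber virtual class in the following form.

1. The map $\mathfrak R\to\mathfrak P_n$ is proper and of Deligne–Mumford type, and $\overline M^\sim=\overline M\times_{\mathfrak P_n}\mathfrak R$.
2. Maps with smooth domain and unexpanded target are dense in $\mathfrak R$.
3. $[\overline M^\sim]^{\rm vir}=\varphi^![\mathfrak R]$.

This is Li's construction expressed through a universal target. See [AMW, §2.2] for this form of his obstruction theory, and [CMW], [MW, §5], [BHPSS, §6] and [MR] for rubber targets. These are deformation-theoretic facts about the definition of $\mathsf{DR}$, independent of any formula for it.

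On the dense open set in item 2, a rubber map is a trivialization of $L$ up to scale. So $\mathfrak R$ maps properly and birationally onto $\mathfrak Z_n$. Virtual pull-back commutes with such push-forwards ([Co, Theorem 5.0.1], [HW]). Therefore
$$\mathsf{DR}_{g,A,\beta}(X,S)=\varphi^![\mathfrak Z_n].$$

### Applying Theorem 2

The operation $\varphi^!$ commutes with smooth pull-back and with the operations that define $\mathsf P^g$. So Theorem 2 gives
$$\varphi^![\mathfrak Z_n]=\mathsf P^g\cap[\overline M]^{\rm vir} \tag{10}$$
after pull-back along the smooth map $\overline M\times_{\mathfrak P}\mathfrak X_\nu\to\overline M$.

For suitable $\nu$ this map has a section: take $H$ to be a high power of $\omega_\pi(\sum x_i)\otimes f^*\mathcal O_X(3)$, with $\mathcal O_X(1)$ ample. The pull-back is then injective, so (10) holds on $\overline M$.

It remains to expand (1) on $\overline M$. The space $\overline M^{(m)}$ is the disjoint union of $2^mm!/|\mathrm{Aut}\,\Gamma|$ copies of $\overline M_\Gamma$, for each $\Gamma$ with $m$ edges. By the splitting axiom [Be], the class $j_m^![\overline M]^{\rm vir}$ restricts to $[\overline M_\Gamma]^{\rm vir}$ on each copy.

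The degree of $L$ at a vertex $v$ is $\int_{\beta(v)}c_1(S)-\sum_{i\text{ at }v}a_i$. So the weightings of Section 2 are those of Theorem 1. The edge factors agree because $\ell=-\psi_h-\psi_{h'}$. Finally, the $i$th marked section has self-intersection $-\psi_i$, so on $\overline M_\Gamma$,
$$-\tfrac12\eta=-\tfrac12\sum_v\eta(v)+\sum_{i=1}^n\big(a_i\xi_i+\tfrac12a_i^2\psi_i\big).$$
Thus the right side of (10) is the class in Theorem 1. ∎
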